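# Complete intersection or wild: subcategories of derived categories of commutative rings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the thick subcategories of the bounded derived category of a commutative noetherian ring are classified by a topological space if and only if the ring is locally a complete intersection. For every other ring, the lattice of thick subcategories is not even modular, and its classification contains that of the simple finite-dimensional modules over every finitely generated algebra over a residue field. The dichotomy extends to preaisles closed under summands. For rings with an embedded deformation, it also holds for the singularity category and for resolving subcategories of modules. There is no restriction on the characteristic.

## 1. Introduction

Let $R$ be a commutative noetherian ring. Write $\mathsf D^b(R)$ for the bounded derived category of $\operatorname{mod}R$ and $\mathsf D_{sg}(R)$ for the singularity category. A *suspended* subcategory is a nonempty preaisle closed under direct summands. Thick and suspended subcategories of a triangulated category $\mathcal T$ form lattices $\operatorname{Thick}\mathcal T\subseteq\operatorname{Susp}\mathcal T$.

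### Known results

Hopkins and Neeman classified the thick subcategories of perfect complexes [N1]. For quotients of regular rings by regular sequences, there are classifications of:

- thick subcategories of $\mathsf D_{sg}(R)$ and $\mathsf D^b(R)$, by Stevenson [S1, S2] and, in the artinian case, Carlson–Iyengar [CI];
- resolving subcategories of $\operatorname{mod}R$, by Dao–Takahashi [DT];
- suspended subcategories containing $R$, by Takahashi [T1];
- all suspended subcategories, also over schemes, by Hrbek–Lank–Le Gros–Pavon [HLLP].

These classifications use supports, so the resulting lattices are distributive. Conversely, a distributive lattice of thick subcategories is always the lattice of open sets of a space [GS1].

Pollitz [Po] proved that over a local ring that is not a complete intersection, some complexes are not proxy small; see also [KT]. This obstructs the known classifications, but does not exclude a classification by some other space.

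Elagin and Lunts [EL] record the belief, which they credit to Neeman, that the problem is wild in general. They support it by constructing infinite descending trees of thick subcategories for $k[y_1,\dots,y_N]/(y_1,\dots,y_N)^2$. Gratz and Stevenson [GS2, §8] deduce that distributivity fails for $k[x,y]/(x,y)^2$, and ask for which rings it holds. We answer this for all commutative noetherian rings and prove the expected wildness.

### New results

Let $\Delta_n$ be the quiver with vertices $0,\dots,n$ and one arrow $i\to0$ for each $i\ge1$. It is wild for $n\ge5$. Write $\operatorname{rep}\Delta_n$ for its finite-dimensional representations over $k$.

**Theorem A.** *Let $\mathfrak m$ be a maximal ideal such that $R_{\mathfrak m}$ is not a complete intersection, and put $k=R/\mathfrak m$. For every $n\ge2$ there is an exact functor $\Phi\colon\mathsf D^b(\operatorname{rep}\Delta_n)\to\mathsf D^b(R)$, with values in complexes of finite length homology, such that*
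$$\Phi N\in\operatorname{thick}(\Phi M)\iff N\in\operatorname{thick}(M).$$
*Moreover, $\operatorname{Thick}\mathsf D^b(R)$ is not modular.*

**Corollary.** *In this situation, let $\Lambda$ be any finitely generated associative $k$-algebra. One can attach to each finite-dimensional $\Lambda$-module $M$ a complex $X_M\in\mathsf D^b(R)$ so that $X_N\in\operatorname{thick}(X_M)$ if and only if $N$ lies in the wide subcategory generated by $M$. In particular, non-isomorphic simple modules give distinct thick subcategories.*

**Theorem B.** *For a commutative noetherian ring $R$, the following are equivalent.*

1. *$R$ is locally a complete intersection.*
2. *$\operatorname{Thick}\mathsf D^b(R)$ is isomorphic to the lattice of open sets of a topological space.*
3. *$\operatorname{Thick}\mathsf D^b(R)$ is modular.*
4. *$\operatorname{Susp}\mathsf D^b(R)$ is distributive.*
5. *$\operatorname{Susp}\mathsf D^b(R)$ is modular.*

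Under (1), both lattices are described in §7, without assuming that $R$ is a quotient of a regular ring.

A local ring $R$ has an *embedded deformation* if $\widehat R\cong R'/(f)$, where $(R',\mathfrak m')$ is noetherian local and $f\in\mathfrak m'^2$ is a non-zero-divisor. The next theorem is a converse to the classifications in [S1, DT, T1].

**Theorem C.** *Let $R$ be a local ring with an embedded deformation. Consider the lattices of thick subcategories of $\mathsf D_{sg}(R)$, of suspended subcategories of $\mathsf D^b(R)$ containing $R$, and of resolving subcategories of $\operatorname{mod}R$.*

*If $R$ is a complete intersection, all three are distributive. Otherwise none is modular, each contains the poset $\operatorname{Thick}\mathsf D^b(\operatorname{rep}\Delta_n)$ for every $n$, and the equivalence in Theorem A remains true in $\mathsf D_{sg}(R)$.*

Some hypothesis is needed in Theorem C. An artinian dominant ring, such as an artinian Golod ring, has only the trivial thick subcategories in $\mathsf D_{sg}(R)$ [T2, KM].

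### Method

Koszul duality replaces $R$ by a dg algebra whose cohomology is the enveloping algebra of a homotopy Lie algebra. This dg algebra need not be formal, and little is known about the Lie algebra in general. We use essentially one fact about it: some element of degree two does not act locally nilpotently.

We degenerate the dg algebra so that only brackets with this element survive. The cohomology of the limit is a ring of differential operators in one derivation, over which quiver representations can be encoded as differential equations. An algebraic microlocalization then carries Hom-vanishing statements back to $R$.

## 2. A criterion for wildness

All subcategories are strictly full. Call a class $\mathcal C\ni0$ in an abelian category *closed* if it contains the kernel and cokernel of every morphism between its objects. It is *wide* if it is also closed under extensions. Wide subcategories are closed under images and summands. Let $\operatorname{Filt}\mathcal C$ consist of the objects with a finite filtration whose factors lie in $\mathcal C$.

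**Lemma 2.1.** *If $\mathcal C$ is closed, then $\operatorname{Filt}\mathcal C$ is wide.*

*Proof.* Let $f\colon M\to N$ be a morphism in $\operatorname{Filt}\mathcal C$.

First let $M\in\mathcal C$, and induct on the length of a filtration of $N$. Choose $N'\subseteq N$ with a shorter filtration and $N/N'\in\mathcal C$. Put $M'=\ker(M\to N/N')\in\mathcal C$. Then $\ker f=\ker(M'\to N')$, and $\operatorname{coker}f$ is an extension of $\operatorname{coker}(M\to N/N')$ by $\operatorname{coker}(M'\to N')$.

In general, choose $M'\subseteq M$ in $\mathcal C$ such that $M/M'$ has a shorter filtration. By the first case, induction applies to $\bar f\colon M/M'\to N/f(M')$. We have $\operatorname{coker}f=\operatorname{coker}\bar f$, and $\ker f$ is an extension of $\ker\bar f$ by $\ker(f|_{M'})$. ∎

A special case is due to Ringel [Ri, 1.2]. If every nonzero morphism between objects of $\mathcal S$ is invertible, then $\operatorname{Filt}\mathcal S$ is wide, and its objects have finite length in it. Note also that $\operatorname{Hom}(\mathcal C,\mathcal C')=0$ implies $\operatorname{Hom}(\operatorname{Filt}\mathcal C,\operatorname{Filt}\mathcal C')=0$.

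Fix $n\ge2$. Let $\Phi\colon\mathsf D^b(\operatorname{rep}\Delta_n)\to\mathcal T$ be exact and let $\mathcal K\subseteq\mathcal T$ be thick. Write $\langle\mathcal W\rangle=\operatorname{thick}(\Phi\mathcal W\cup\mathcal K)$. We call $(\Phi,\mathcal K)$ a *wild pair* if:

- **(a)** $\Phi M\notin\mathcal K$ for every nonzero representation $M$;
- **(b)** $\langle\mathcal W\rangle\cap\langle\mathcal W'\rangle=\mathcal K$ whenever $\mathcal W,\mathcal W'\subseteq\operatorname{rep}\Delta_n$ are wide and $\operatorname{Hom}(\mathcal W,\mathcal W')=0$.

**Proposition 2.2.** *For a wild pair, $\Phi N\in\langle M\rangle$ if and only if $N\in\operatorname{thick}(M)$. The lattice of thick subcategories containing $\mathcal K$ is not modular.*

*Proof.* Intersection with $\operatorname{rep}\Delta_n$ is a bijection from thick subcategories of its derived category to wide subcategories [Bru]. Let $\mathcal W\subseteq\mathcal W'$ correspond to $\operatorname{thick}(M)\subseteq\Phi^{-1}\langle M\rangle$.

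Suppose $\mathcal W\ne\mathcal W'$. Then some simple object $S$ of $\mathcal W'$ is not in $\mathcal W$. If there were nonzero maps $W_1\to S\to W_2$ with $W_1,W_2\in\mathcal W$, then $S$ would be the image of their composite, and so would lie in $\mathcal W$. Hence $\operatorname{Hom}(\mathcal W,S)=0$ or $\operatorname{Hom}(S,\mathcal W)=0$. Applying (b) to $\mathcal W$ and $\operatorname{Filt}\{S\}$ gives $\Phi S\in\mathcal K$, contrary to (a). This proves the first assertion.

Let $S_i$ be the simple representations. For $i=1,2$ take the nonsplit extension $0\to S_0\to M_i\to S_i\to0$. Put
$$\mathcal X=\langle S_1\rangle,\qquad\mathcal Y=\langle M_1\oplus M_2\rangle,\qquad\mathcal Z=\langle S_1\oplus S_2\rangle.$$
The subcategories $\operatorname{add}(S_1\oplus S_2)$ and $\operatorname{add}(M_1\oplus M_2)$ are wide, with no nonzero maps from the first to the second. Also $\mathcal X\vee\mathcal Y$ contains $\Phi S_0$, hence $\Phi S_2$. Therefore
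$$\mathcal Y\cap\mathcal Z\subseteq\mathcal X\subsetneq\mathcal Z\subseteq\mathcal X\vee\mathcal Y,\tag{2.1}$$
which contradicts the modular law. ∎

## 3. The Koszul dual

In §§3–6, $R,\mathfrak m,k$ are as in Theorem A. Let $K$ be the Koszul dg algebra over $R_{\mathfrak m}$ on minimal generators $t_1,\dots,t_e$ of its maximal ideal. Base change and restriction give functors
$$\kappa\colon\mathsf D^b(R)\to\operatorname{thick}_K(k),\qquad\iota\colon\operatorname{thick}_K(k)\to\mathsf D^b(R).$$

**Lemma 3.1.** *One has $\operatorname{thick}(\kappa\iota N)=\operatorname{thick}(N)$ for every $N\in\operatorname{thick}_K(k)$.*

*Proof.* Let $K_i$ be the Koszul algebra on $t_1,\dots,t_i$. It suffices to prove the analogous statement for each $K_{i-1}\to K_i$.

The kernel of the multiplication $K_i\otimes_{K_{i-1}}K_i\to K_i$ is the bimodule $K_i[1]$. This gives a functorial triangle
$$K_i\otimes_{K_{i-1}}N\to N\xrightarrow{\theta_N}N[2]\to.$$
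For $N=k$ it yields an exact sequence
$$\operatorname{Ext}^1_{K_i}(k,k)\to\operatorname{Ext}^1_{K_{i-1}}(k,k)\to k\xrightarrow{\theta_k}\operatorname{Ext}^2_{K_i}(k,k).$$
The space $\operatorname{Ext}^1_{K_i}(k,k)=\operatorname{Ext}^1_{H_0(K_i)}(k,k)$ has dimension $e-i$. So the first map is not surjective, and $\theta_k=0$.

By naturality, the objects on which $\theta$ is nilpotent form a thick subcategory. Thus $\theta_N^m=0$ for some $m$. Then $N[1]$ is a summand of $\operatorname{cone}(\theta_N^m)$, which lies in $\operatorname{thick}(\operatorname{cone}\theta_N)$. The other inclusion follows from the triangle. ∎

Choose a minimal Cohen presentation $\widehat{R_{\mathfrak m}}=Q/I$ and a minimal model $Q[X]\to Q/I$; see [A3, §7.2]. The dg algebra $A=k\otimes_QQ[X]=k[X]$ is free strictly graded-commutative on finite sets $X_i$ of variables of homological degree $i\ge1$. Its differential satisfies $dX\subseteq(X)^2$. As an augmented dg ring, $A$ is quasi-isomorphic to $K$. We use four known facts.

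- **(F1)** The algebra $U=\operatorname{Ext}_A(k,k)$ is the enveloping algebra of the graded Lie algebra $\pi=\pi^{\ge2}(R_{\mathfrak m})$. Here $\pi^{i+1}=(kX_i)^*$, and the bracket is dual to the quadratic part of $d$, up to signs depending on degrees. The Poincaré–Birkhoff–Witt (PBW) theorem holds for $U$. See [A1], [A3, §10], [Bri, §2].
- **(F2)** Since $R_{\mathfrak m}$ is not a complete intersection, $|X_1|\ge2$ and $X_i\ne\emptyset$ for all $i\ge1$ [Ha].
- **(F3)** For the same reason, $\operatorname{Ext}_{Q[X_1]}(Q/I,k)$ is infinite-dimensional [Po, 3.3.2].
- **(F4)** An embedded deformation gives a nonzero central element in $\pi^2$ [A2]; see also [BGP, §4].

Let $E$ be the graded $k$-dual of the reduced bar construction of $A$. It is a degreewise finite-dimensional dg algebra with $H(E)=U$. The functor $\operatorname{RHom}_A(-,k)$ identifies $\operatorname{thick}_A(k)^{op}$ with the category $\operatorname{perf}E$ of perfect left dg modules. From now on we regard our functors as
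$$\kappa\colon\mathsf D^b(R)^{op}\to\operatorname{perf}E,\qquad\iota\colon\operatorname{perf}E\to\mathsf D^b(R)^{op}.$$
With this convention $H(\kappa R)=k$.

In any ring,
$$s^Nu=\sum_j\binom Nj(\operatorname{ad}s)^j(u)\,s^{N-j}.\tag{3.1}$$
This identity and its mirror image show that a multiplicative set of non-zero-divisors $s$ with $\operatorname{ad}s$ locally nilpotent is a two-sided Ore set. The localization is flat on both sides.

For $c\in\pi^2$, let $E/\!\!/c$ be the cone of right multiplication $c\colon E[-2]\to E$.

**Lemma 3.2.** *If $0\ne c\in\pi^2$ and $\operatorname{ad}c$ is locally nilpotent on $\pi$, then $\kappa R\in\operatorname{thick}(E/\!\!/c)$.*

*Proof.* The derivation $\operatorname{ad}c$ is locally nilpotent on $U$, and $c$ is a non-zero-divisor by PBW. So the Ore localization $U[c^{-1}]$ exists.

Let $\ell$ be the Bousfield localization of $\mathsf D(E)$ whose kernel is generated by $E/\!\!/c$. A dg module is local exactly when $c$ acts bijectively on its cohomology. The telescope of right multiplication by $c$ on $E$ has cohomology $U[c^{-1}]$. It is therefore local, and equals $\ell E$.

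It follows that the natural map $U[c^{-1}]\otimes_UH(N)\to H(\ell N)$ is bijective for $N=E$, hence for all perfect $N$. Thus $\ell\kappa R=0$. As $\kappa R$ is compact, it lies in $\operatorname{thick}(E/\!\!/c)$ by [N2, Theorem 2.1]. ∎

The next fact goes back to Avramov and Halperin [AH].

**Lemma 3.3.** *There is $z\in X_1$ whose dual basis element $x\in\pi^2$ does not act locally nilpotently on $\pi$.*

*Proof.* Suppose not. By Lemma 3.2, $A\in\operatorname{thick}_A(\operatorname{cone}(x\colon k\to k[2]))$ for every dual basis element $x$.

Restrict to the exterior subalgebra $k[X_1]$. Its Ext algebra is the polynomial ring on the restrictions of these elements. The module $\operatorname{Ext}_{k[X_1]}(A,k)$ is finitely generated, since $A\in\operatorname{thick}(k)$, and it is killed by a power of each variable. So it is finite-dimensional. But it equals $\operatorname{Ext}_{Q[X_1]}(Q/I,k)$, contrary to (F3). ∎

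## 4. Degeneration to differential operators

Fix $z$ and $x$ as in Lemma 3.3. Put $X'=X\setminus\{z\}$, and let $V\subseteq\pi$ be spanned by the duals of the elements of $X'$.

Give $z$ *weight* $0$ and all other variables weight $1$. We have $dz=0$, $z^2=0$ and $dX\subseteq(X)^2$, so $d$ does not lower weight. Its weight-preserving part $d_0$ is a differential with $d_0X'\subseteq z\cdot kX'$.

The algebra $E$ inherits a weight grading. Its differential is $\sum_{j\ge0}\mathsf d_j$, where $\mathsf d_j$ lowers weight by $j$. The dg algebra $E_0=(E,\mathsf d_0)$ is the dual bar construction of $(k[X],d_0)$.

In §§4–6, *graded*, *homogeneous* and *shift* refer to the bigrading by (cohomological degree, weight).

**Lemma 4.1.** *The algebra $G=H(E_0)$ is the differential operator ring*
$$G=\bigl(\operatorname{Sym}V_{\rm ev}\otimes\textstyle\bigwedge V_{\rm odd}\bigr)[x;\delta],\qquad xf-fx=\delta f.$$
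*Here $x$ has bidegree $(2,0)$ and $V^i$ has bidegree $(i,1)$. The derivation $\delta$ preserves $V$ and is not locally nilpotent on $V$.*

*Proof.* We use Priddy's argument [Pr]. The algebra $E_0$ is free on generators dual to the nonconstant monomials of $k[X]$. Give the dual of a product of $j$ variables auxiliary degree $j-1$. Since $d_0$ is quadratic, $\mathsf d_0$ lowers auxiliary degree by one.

Filter by the total number of variables. The associated graded complex is the dual bar construction of the Koszul algebra $(k[X],0)$, so its cohomology lies in auxiliary degree zero. The filtration is finite in each degree, so the same holds for $E_0$.

Thus $G$ is generated by $x$ and $V$, with one relation for each quadratic monomial. Monomials in $X'$ say that the elements of $V$ graded-commute and that the odd ones square to zero. Monomials involving $z$ give $[x,v]=\delta v$. Here $\delta$ is, up to signs depending on degrees, the transpose of $d_0\colon kX'\to z\cdot kX'$.

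By (F1), up to such signs $\delta$ is the operator induced by $\operatorname{ad}x$ on $\pi/kx$. Since $[x,x]=0$, this operator is not locally nilpotent. ∎

Let $h$ be a central variable of bidegree $(0,1)$. Define the Rees algebra $\widetilde E=E[h]$ with differential $\sum h^j\mathsf d_j$. This differential preserves weight, and
$$\widetilde E/(h-1)=E,\qquad\widetilde E/h=E_0.$$

**Lemma 4.2.** *The element $h$ is a non-zero-divisor on $\widetilde U=H(\widetilde E)$. Hence $H(\widetilde E/h^m)=\widetilde U/h^m$ and $\widetilde U/h=G$.*

*Proof.* The complex $\widetilde E$ consists of weight-graded free $k[h]$-modules of finite rank. Write $H^i(\widetilde E)$ as the sum of a free module of rank $r_i$ and $\tau_i$ nonzero cyclic $h$-power-torsion modules. Then $\dim U^i=r_i$ and $\dim G^i=r_i+\tau_i+\tau_{i+1}$. These dimensions agree by PBW and Lemma 4.1. So all $\tau_i$ vanish. ∎

Let $\widetilde{\mathcal T}$ be the category of perfect weight-graded dg $\widetilde E$-modules. Let $\mathcal T_h$ be the thick subcategory generated by the shifts of $\widetilde E/h$. Setting $h=1$ defines $q\colon\widetilde{\mathcal T}\to\operatorname{perf}E$.

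Weight-graded dg $\widetilde E[h^{-1}]$-modules are equivalent to dg $E$-modules. By [N2, Theorem 2.1], $q$ therefore induces a fully faithful functor $\widetilde{\mathcal T}/\mathcal T_h\to\operatorname{perf}E$ that is essentially surjective up to summands. We obtain a lattice isomorphism
$$q^{-1}\colon\operatorname{Thick}(\operatorname{perf}E)\xrightarrow{\ \sim\ }\{\mathcal X\in\operatorname{Thick}\widetilde{\mathcal T}:\mathcal X\supseteq\mathcal T_h\}.\tag{4.1}$$

## 5. Quiver representations as differential equations

Let $\Sigma$ be the set of nonzero homogeneous elements of the polynomial ring $P=\operatorname{Sym}V_{\rm ev}$. Put $L=\Sigma^{-1}P$ and $C=\ker(\delta\colon L\to L)$. Both are graded fields: their nonzero homogeneous elements are units.

A torsion-free graded $k[\delta]$-module with degrees bounded below is free. So $V_{\rm odd}=T\oplus F$, where $\delta$ is locally nilpotent on $T$ and $F$ is free over $k[\delta]$. The space $V_{\rm ev}$ has a similar decomposition. Define
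$$\mathcal O=L\otimes\textstyle\bigwedge F,\qquad\mathcal D=\mathcal O[x;\delta],\qquad\Gamma=\Sigma^{-1}G=(\mathcal O\otimes\bigwedge T)[x;\delta].$$

**Lemma 5.1.** *Let $\nu\in L$ have bidegree $(2,0)$, and let $\nabla=\delta+\nu$ act on $\mathcal O$. Then $\ker\nabla\subseteq L$, and $\nabla$ is not surjective.*

*Proof.* For $j\ge1$, antisymmetrization embeds $\bigwedge^jF$ in $F^{\otimes j}$, in every characteristic. The latter is free over $k[\delta_1,\dots,\delta_j]$, and $\delta$ acts on it as $\sum\delta_i$. So $\delta$ is injective on $\bigwedge^jF$.

The operator $\nabla$ preserves $L\otimes\bigwedge^jF$. Decompose a nonzero element $f$ of this space by the degree of the second factor. If $f_{\rm top}$ is its top component, then $\nabla f$ has top component $(1\otimes\delta)f_{\rm top}\ne0$. This proves $\ker\nabla\subseteq L$. If $F\ne0$, it also shows that a nonzero element of lowest degree in $F$ is not in the image.

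Now suppose $F=0$. By Lemma 4.1, the $k[\delta]$-module $V_{\rm ev}$ has a direct summand with basis $u_0,u_1,\dots$ and $\delta u_s=u_{s+1}$. Let $\partial_s=\partial/\partial u_s$, taken to vanish on a $\delta$-stable complement. Checking on generators gives $[\partial_{s+1},\delta]=\partial_s$ on $L$. Choose $r\ge0$ with $\partial_s\nu=0$ for $s>r$. Then
$$\partial_{s+1}\nabla f=\nabla\partial_{s+1}f+\partial_sf\qquad(s\ge r).$$

Put $g=u_{r+1}^2$ if $\operatorname{char}k\ne2$, and $g=u_{r+1}u_r$ otherwise. Suppose $\nabla f=g$. Since $\partial_sf=0$ for large $s$, descending induction gives $\partial_sf=0$ for all $s>r$, and then $\partial_rf=\partial_{r+1}g$.

If $\operatorname{char}k\ne2$, we get $0=\partial_{r+1}\partial_rf=2$, a contradiction. In characteristic $2$ we get $\partial_r^2f=1$. But there $\partial_r^2$ is a derivation that vanishes on generators, so it is zero. ∎

By (F2), there are nonzero $y_j\in V^{2j}$ for $j=1,2,3$. Put
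$$\lambda_i=\frac{y_3}{y_2}\left(\frac{y_1y_3}{y_2^2}\right)^i\qquad(0\le i\le n).$$
These elements have bidegree $(2,0)$. For $i\ne j$, the difference $\lambda_i-\lambda_j$ has a pole of order at least $3$ along $y_2=0$. Since $\delta P\subseteq P$, a logarithmic derivative $\delta f/f$ has at most a simple pole there. Lemma 5.1 therefore gives
$$\ker(\delta+\lambda_j-\lambda_i\colon\mathcal O\to\mathcal O)=\begin{cases}C&i=j,\\0&i\ne j.\end{cases}\tag{5.1}$$
For $1\le i\le n$, choose a homogeneous $g_i\in\mathcal O$ outside the image of $\delta+\lambda_0-\lambda_i$.

Let $\rho=(W_i,\ \phi_i\colon W_i\to W_0)$ be a representation of $\Delta_n$. Place $W_0$ in bidegree $(0,0)$ and $W_i$ in bidegree $|g_i|-(2,0)$. Put $W=\bigoplus W_i$, $g_0=0$ and $\phi_0=0$. Define a graded $\mathcal D$-module $N(\rho)=\mathcal O\otimes_kW$ by
$$xw=\lambda_iw+g_i\phi_i(w)\qquad(w\in W_i)\tag{5.2}$$
and the Leibniz rule. The functor $N$ is exact.

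**Lemma 5.2.** *The graded space of $\mathcal D$-linear maps $N(\rho)\to N(\rho')$ is $C\otimes_k\operatorname{Hom}(\rho,\rho')$.*

*Proof.* Write a homogeneous $\mathcal O$-linear map as a matrix with entries $\psi_{ji}\in\mathcal O\otimes\operatorname{Hom}_k(W_i,W_j')$, and impose commutation with $x$.

For $j\ge1$ we get $(\delta+\lambda_j-\lambda_0)\psi_{j0}=0$. So $\psi_{j0}=0$ by (5.1). We then get $\delta\psi_{00}=0$, and $(\delta+\lambda_j-\lambda_i)\psi_{ji}=0$ for $i,j\ge1$. Hence each $\psi_{ii}$ has entries in $C$, and $\psi_{ji}=0$ for distinct $i,j\ge1$.

The remaining equations are
$$(\delta+\lambda_0-\lambda_i)\psi_{0i}=g_i(\psi_{00}\phi_i-\phi_i'\psi_{ii})\qquad(i\ge1).$$
The operator on the left is $C$-linear, and its image does not contain $g_i$. As $C$ is a graded field, $\psi_{00}\phi_i=\phi_i'\psi_{ii}$. Finally $\psi_{0i}=0$ by (5.1). The reverse inclusion is clear. ∎

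We now restore the variables in $T$, of which there may be infinitely many.

**Proposition 5.3.** *To each wide $\mathcal W\subseteq\operatorname{rep}\Delta_n$ one can attach a closed, shift-stable class $\mathcal W^\sharp$ of graded $\Gamma$-modules such that:*

1. *$\Gamma\otimes_{\mathcal D}N(\rho)\in\mathcal W^\sharp$ for all $\rho\in\mathcal W$;*
2. *$\operatorname{Hom}(\mathcal W,\mathcal W')=0$ implies $\operatorname{Hom}(\mathcal W^\sharp,\mathcal W'^\sharp)=0$.*

*Proof.* Let $S$ be a simple object of $\mathcal W$. The ring $L\otimes_k\operatorname{End}S$ is a central localization of a polynomial ring over a division ring, so it is a domain. Its subring $C\otimes_k\operatorname{End}S$ has finite rank over $C$, and hence is a graded division ring.

By Lemma 5.2, every nonzero map between shifts of the modules $N(S)$, for $S$ simple in $\mathcal W$, is invertible. The iterated extensions of these shifts thus form a wide subcategory $\mathcal W^\flat$ of graded $\mathcal D$-modules. Its objects are finitely generated over $\mathcal D$ and have finite length in $\mathcal W^\flat$. It contains $N(\mathcal W)$.

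Let $\mathcal W^\sharp$ consist of the graded $\Gamma$-modules that are directed unions of $\mathcal D$-submodules in $\mathcal W^\flat$. Consider a map $f\colon\bigcup M_\alpha\to\bigcup M_\beta'$ of such modules. Each $f(M_\alpha)$ lies in some $M'_\beta$. So $\ker f\cap M_\alpha$ and $f(M_\alpha)$ lie in $\mathcal W^\flat$, and $\ker f\in\mathcal W^\sharp$.

For fixed $\beta$, the modules $M'_\beta\cap f(M_\alpha)$ form a directed family of subobjects of $M'_\beta$ in $\mathcal W^\flat$. By finite length this family has a largest member. Thus $M'_\beta/(M'_\beta\cap\operatorname{im}f)\in\mathcal W^\flat$, and $\operatorname{coker}f\in\mathcal W^\sharp$.

Assertion (2) follows from Lemma 5.2 and the same use of finite generation.

For (1), write $\Gamma\otimes_{\mathcal D}N(\rho)=\bigwedge T\otimes_kN(\rho)$. Since $\delta$ is locally nilpotent on $\bigwedge T$, this is the directed union of the $\mathcal D$-submodules $Z\otimes N(\rho)$, with $Z\subseteq\bigwedge T$ graded, finite-dimensional and $\delta$-stable. A full flag with $\delta Z_j\subseteq Z_{j-1}$ filters $Z\otimes N(\rho)$ by shifts of $N(\rho)$. (The sign twist in an odd shift is removed by $v\mapsto(-1)^{\deg v}v$.) ∎

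## 6. Proof of Theorem A

**Step 1: a cohomological functor.** Let $\Sigma_m\subseteq\widetilde U/h^m$ be the set of homogeneous lifts of elements of $\Sigma$.

Each $s\in\Sigma$ is a non-zero-divisor in $G$. Also $\operatorname{ad}s$ lowers the degree in $x$, so it is locally nilpotent. By Lemma 4.2, the finite $h$-adic filtration of $\widetilde U/h^m$ has shifts of $G$ as factors. Both properties therefore pass to $\Sigma_m$. By (3.1), we have a flat localization
$$\Gamma_m=\Sigma_m^{-1}(\widetilde U/h^m).$$
Its $m$ successive $h$-adic factors are shifts of $\Gamma_m/h=\Gamma$.

Let $\mathcal A$ be the product over $m\ge1$ of the categories of graded $\Gamma_m$-modules. Let $\mathcal B$ be its Serre quotient by the sequences killed by a power of $h$ independent of $m$. Define
$$\mathbb H\colon\widetilde{\mathcal T}\to\mathcal B,\qquad M\mapsto\Bigl(\Gamma_m\otimes_{\widetilde U/h^m}H\bigl(\widetilde E/h^m\otimes^{\mathbf L}_{\widetilde E}M\bigr)\Bigr)_m.$$
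This functor is cohomological and commutes with shifts up to isomorphism. Its kernel $\widetilde{\mathcal K}$ is thick. It contains $\mathcal T_h$, because $h$ acts as zero on $\widetilde E/h$.

**Step 2: lifting the equations.** Choose $s\in\Sigma$ with $s\lambda_i,sg_i\in G$ for all $i$. By Lemma 4.2, lift $s(x-\lambda_i)$ and $sg_i$ to homogeneous cocycles $a_i,b_i\in\widetilde E$.

Let $\widetilde\Phi(\rho)$ be the cone of the $\widetilde E$-linear map from the appropriate shift of $\widetilde E\otimes_kW$ to $\widetilde E\otimes_kW$ given by
$$w\mapsto a_iw-b_i\phi_i(w)\qquad(w\in W_i).\tag{6.1}$$
This is an exact functor from representations to dg modules. By totalization it extends to an exact functor $\widetilde\Phi\colon\mathsf D^b(\operatorname{rep}\Delta_n)\to\widetilde{\mathcal T}$.

Over $\Gamma$, the map (6.1) is, up to the unit $s$, the presentation given by (5.2). That presentation is monic in $x$, hence injective, and its cokernel is $\Gamma\otimes_{\mathcal D}N(\rho)$.

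Over $\Gamma_m$, the map (6.1) is therefore injective on every $h$-adic factor. So it is injective, and the $m$ successive $h$-adic factors of its cokernel $N_m$ are shifts of $\Gamma\otimes_{\mathcal D}N(\rho)$. We have $\mathbb H\widetilde\Phi(\rho)=(N_m)_m$.

If $\rho\ne0$, then $h^{m-1}N_m\ne0$ for every $m$. Thus $(\widetilde\Phi,\widetilde{\mathcal K})$ satisfies (a).

**Step 3: condition (b).** In $\mathcal B$, multiplication by $h$ is an isomorphism onto a shift. Every morphism $M\to M'$ in $\mathcal B$ comes from $\mathcal A$ after multiplication by a power of $h$. Indeed, it is represented by a map $M_1\to M'/M_2$ with $h^jM\subseteq M_1$ and $h^jM_2=0$ for some $j$, and we can compose with $h^j$ on both sides.

Regard $\mathcal W^\sharp$ as a class of $\Gamma_m$-modules. By Lemma 2.1, $\prod_m\operatorname{Filt}(\mathcal W^\sharp)$ is closed and shift-stable in $\mathcal A$. By the previous paragraph, so is its essential image in $\mathcal B$. Let $\mathcal B_{\mathcal W}$ be the result of applying $\operatorname{Filt}$ to this image. It is wide and shift-stable, so $\mathbb H^{-1}(\mathcal B_{\mathcal W})$ is thick. Step 2 and Proposition 5.3(1) give
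$$\operatorname{thick}(\widetilde\Phi\mathcal W\cup\widetilde{\mathcal K})\subseteq\mathbb H^{-1}(\mathcal B_{\mathcal W}).$$

If $\operatorname{Hom}(\mathcal W,\mathcal W')=0$, then Proposition 5.3(2) and the description of morphisms give $\operatorname{Hom}(\mathcal B_{\mathcal W},\mathcal B_{\mathcal W'})=0$. An object of both subcategories is then zero. This proves (b), so $(\widetilde\Phi,\widetilde{\mathcal K})$ is a wild pair.

**Step 4: return to $R$.** Let $\mathcal K_E\subseteq\operatorname{perf}E$ correspond to $\widetilde{\mathcal K}$ under (4.1). Then $(q\widetilde\Phi,\mathcal K_E)$ is a wild pair. Put
$$\Phi=\iota q\widetilde\Phi,\qquad\mathcal K=\kappa^{-1}(\mathcal K_E).$$
Lemma 3.1 gives (a) for this pair. It also shows that $\kappa$ maps $\operatorname{thick}(\Phi\mathcal W\cup\mathcal K)$ into $\operatorname{thick}(q\widetilde\Phi\mathcal W\cup\mathcal K_E)$, which gives (b). So $(\Phi,\mathcal K)$ is a wild pair in $\mathsf D^b(R)^{op}$, and Proposition 2.2 applies.

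Passing to the opposite category does not change thick subcategories. Finally, $\mathsf D^b(\operatorname{rep}\Delta_n)$ is equivalent to its opposite, by vector space duality and the reflection functor at the vertex $0$. Composing with this equivalence makes $\Phi$ covariant. ∎

**Addendum 6.1.** *If $R_{\mathfrak m}$ has an embedded deformation, then $R\in\mathcal K$.*

*Proof.* By (F4) there is a nonzero central $c\in\pi^2$. Since $x$ is not central, $c=\alpha x+y$ with $\alpha\in k$ and $0\ne y\in V^2$.

The space $E^2=(kX_1)^*=\pi^2$ consists of cocycles. So $\alpha hx+y$ is a homogeneous cocycle of $\widetilde E$. It lifts $y\in\Sigma$, so it is invertible in every $\Gamma_m$, and its cone lies in $\widetilde{\mathcal K}$. Applying $q$ gives $E/\!\!/c\in\mathcal K_E$. By Lemma 3.2, $\kappa R\in\mathcal K_E$. ∎

*Proof of the Corollary.* Let $\Lambda$ have $r$ generators. Send $M$ to the space $M\oplus M$ together with its two coordinate subspaces, the diagonal, and the graphs of the generators. This is the standard fully faithful exact functor into $\operatorname{rep}\Delta_{r+3}$. Let $\mathcal C$ be its essential image, and put $X_M=\Phi M$.

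If $\mathcal W$ is wide in $\mathcal C$, its wide closure in $\operatorname{rep}\Delta_{r+3}$ is $\operatorname{Filt}\mathcal W$, by Lemma 2.1. Since $\mathcal C$ is closed, induction on the length of a filtration gives $\mathcal C\cap\operatorname{Filt}\mathcal W=\mathcal W$. Now apply Theorem A and [Bru]. ∎

## 7. Locally complete intersections

### Localization

Let $\mathcal X\subseteq\mathsf D^b(R)$ be suspended. Let $\mathcal X_{\mathfrak p}$ consist of the summands of the objects $X_{\mathfrak p}$ with $X\in\mathcal X$. Since Hom commutes with localization, $\mathcal X_{\mathfrak p}$ is suspended, and it is thick if $\mathcal X$ is. Put
$$B(M,\mathcal X)=\{\mathfrak p:M_{\mathfrak p}\notin\mathcal X_{\mathfrak p}\}.$$
The following argument is adapted from [T1, §§3, 5]. We write $K(\mathbf r)$ for a Koszul complex.

**Lemma 7.1.** *Let $J$ be the ideal of those $r\in R$ for which $r\cdot\mathrm{id}_M$ factors through an object of $\mathcal X$.*

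1. *$B(M,\mathcal X)$ is the closed set defined by $J$. It is empty if and only if $M\in\mathcal X$.*
2. *If $\mathfrak p$ is minimal in $B(M,\mathcal X)$, then $K(\mathbf r)\otimes M_{\mathfrak p}\notin\mathcal X_{\mathfrak p}$ for some system of parameters $\mathbf r$ of $R_{\mathfrak p}$.*

*Proof.* Part (1) follows by clearing denominators.

For (2), localize so that $B(M,\mathcal X)$ is the closed point. Given a parameter, some power $r$ of it factors as $M\xrightarrow{u}X\to M$ with $X\in\mathcal X$. The octahedral axiom gives a triangle
$$X\to M\oplus\operatorname{cone}u\to K(r)\otimes M\to.$$
So $K(r)\otimes M\notin\mathcal X$, and $B(K(r)\otimes M,\mathcal X)$ is again the closed point. Repeat with the remaining parameters. ∎

### Thick subcategories

Let $(R,\mathfrak m,k)$ be a local complete intersection of codimension $c$. The ring of cohomology operators $S=\widehat R[\chi_1,\dots,\chi_c]$, with $|\chi_i|=2$, acts centrally on $\mathsf D^b(\widehat R)$. All Ext modules are finitely generated over $S$.

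The support variety $\mathsf V(M)$ is the support of $\operatorname{Ext}^*(\widehat M,k)$ in the space $\operatorname{Spec}^*k[\chi]$ of homogeneous primes. It is also the zero locus there of $\operatorname{ann}_S\operatorname{Ext}^*(\widehat M,\widehat M)$; see [AB]. It is empty only for $M=0$. It is contained in the vertex $\{(\chi)\}$ exactly when $M$ is perfect. We use the following theorem [LP, §§2–3]; see [CI] for the artinian case.

- **(F5)** If $M$ has finite length homology and $\mathsf V(M)\subseteq\mathsf V(N)$, then $M\in\operatorname{thick}(N)$.

Here $N$ can be arbitrary, since tensoring with the Koszul complex on $\mathfrak m$ preserves its variety.

Now let $R$ be any locally complete intersection ring. Define
$$\operatorname{Sp}R=\coprod_{\mathfrak p}\operatorname{Spec}^*k(\mathfrak p)[\chi_1,\dots,\chi_{\operatorname{codim}R_{\mathfrak p}}],\qquad\sigma(M)=\coprod_{\mathfrak p}\mathsf V(M_{\mathfrak p}),$$
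and $\sigma(\mathcal X)=\bigcup_{M\in\mathcal X}\sigma(M)$.

**Theorem 7.2.** *For thick $\mathcal X$, one has $M\in\mathcal X$ if and only if $\sigma(M)\subseteq\sigma(\mathcal X)$. The map $\sigma$ sends joins to unions and finite intersections to intersections. Hence it identifies $\operatorname{Thick}\mathsf D^b(R)$ with the open sets of a topology on $\operatorname{Sp}R$.*

*Proof.* Suppose $\sigma(M)\subseteq\sigma(\mathcal X)$ but $M\notin\mathcal X$. Lemma 7.1 gives $M'=K(\mathbf r)\otimes M_{\mathfrak p}\notin\mathcal X_{\mathfrak p}$. The closed set $\mathsf V(M')\subseteq\mathsf V(M_{\mathfrak p})$ has finitely many generic points. So it lies in $\mathsf V(X_{\mathfrak p})$ for a single $X\in\mathcal X$, contrary to (F5).

Joins go to unions by the long exact Ext sequence. The modules $R/\mathfrak p$ show that $\sigma(\mathsf D^b(R))=\operatorname{Sp}R$.

For intersections, the difficulty is that we have no global cohomology operators. Let $\xi\in\sigma(\mathcal X)\cap\sigma(\mathcal Y)$ lie over $\mathfrak p$. Starting from $k(\mathfrak p)$, take successive cones of lifts of generators of $\xi$. This gives a complex $Z'$ of finite length homology over $\widehat{R_{\mathfrak p}}$, equivalently over $R_{\mathfrak p}$, with variety $\overline{\{\xi\}}$. By (F5), $Z'\in\mathcal X_{\mathfrak p}\cap\mathcal Y_{\mathfrak p}$.

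Write $Z'$ as a summand of $X_{\mathfrak p}$ with $X\in\mathcal X$. Clear denominators in the complementary idempotent and take the cone. This gives $Z\in\mathcal X$ with $Z_{\mathfrak p}\cong Z'\oplus Z'[1]$. In particular,
$$Z\in\mathcal X,\qquad\xi\in\sigma(Z),\qquad\mathfrak p\notin B(Z,\mathcal Y).\tag{7.1}$$
Among objects satisfying (7.1), choose $Z$ with $B=B(Z,\mathcal Y)$ minimal. It suffices to show that $B$ is empty.

Suppose $\mathfrak q$ is a minimal element of $B$. As $B$ is closed, $\mathfrak q\not\subseteq\mathfrak p$. The ideal in Lemma 7.1 is finitely generated, so there is $Y\in\mathcal Y$ with $B=B(Z,\operatorname{thick}Y)$. Let hats denote completion at $\mathfrak q$. Let $\theta_1,\dots,\theta_l$ be homogeneous generators of $\operatorname{ann}_S\operatorname{Ext}^*(\widehat Y,\widehat Y)$.

We construct $Z_0=Z$ and $Z_j\in\operatorname{thick}(Z_{j-1})$ inductively. Since $B(Z_{j-1},\operatorname{thick}Y)\subseteq B$, multiplication by a power of the ideal $\mathfrak q$ on $\widehat Z_{j-1}$ factors through an object of $\operatorname{thick}\widehat Y$. The operator $\theta_j$ is nilpotent on that object. So some power $\theta_j^a\colon\widehat Z_{j-1}\to\widehat Z_{j-1}[d]$ is killed by a power of $\mathfrak q$.

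A finitely generated $R_{\mathfrak q}$-module and its completion have the same $\mathfrak q$-power torsion. Hence, up to a unit, $\theta_j^a$ comes from a morphism $\psi\colon Z_{j-1}\to Z_{j-1}[d]$ over $R$ that is killed by a power of $\mathfrak q$. Put $Z_j=\operatorname{cone}\psi$. Since $\psi_{\mathfrak p}=0$, the object $Z_j$ satisfies (7.1).

Every $\theta_j$ is nilpotent on $\widehat Z_l$. Thus $\mathsf V((Z_l)_{\mathfrak q})\subseteq\mathsf V(Y_{\mathfrak q})$. We also have $B(Z_l,\mathcal Y)\subseteq B$. By Lemma 7.1(2) and (F5), $\mathfrak q\notin B(Z_l,\mathcal Y)$. This contradicts minimality. ∎

### Suspended subcategories

Write $\sup M=\sup\{i:H^iM\ne0\}$, and put $f_{\mathcal X}(\mathfrak p)=\sup_{X\in\mathcal X}\sup X_{\mathfrak p}$. The following reduction to thick subcategories is a variant of results in [T1, HLLP]. We give a direct proof.

**Theorem 7.3.** *Let $R$ be locally a complete intersection. The map $\mathcal X\mapsto(\operatorname{thick}\mathcal X,f_{\mathcal X})$ is an order isomorphism from $\operatorname{Susp}\mathsf D^b(R)$ to the set of pairs $(\mathcal Y,f)$ such that $\mathcal Y$ is thick, $f\colon\operatorname{Spec}R\to\mathbb Z\cup\{\pm\infty\}$ is order-preserving, and $\operatorname{Supp}\mathcal Y=\{f>-\infty\}$. Its inverse is*
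$$(\mathcal Y,f)\mapsto\{M\in\mathcal Y:\sup M_{\mathfrak p}\le f(\mathfrak p)\text{ for all }\mathfrak p\}.$$
*This lattice is distributive.*

*Proof.* First let $R$ be local. Suppose $M,X$ have finite length homology, $M\in\operatorname{thick}X$, and $\sup M\le\sup X$. We claim that $M$ lies in the suspended closure $\operatorname{susp}X$. We may assume $R$ is complete.

For a complex $N$, put $N^{(0)}=N$, and let $N^{(j)}$ be the fibre of $\chi_j\colon N^{(j-1)}\to N^{(j-1)}[2]$. Then $N^{(j)}\in\operatorname{susp}N$ and $\sup N^{(j)}=\sup N$. The complex $N^{(c)}$ is perfect.

For perfect complexes, $P\in\operatorname{susp}P'$ if $\sup P_{\mathfrak p}\le\sup P'_{\mathfrak p}$ for all $\mathfrak p$, by [AJS, Theorem 3.11] and [KN, Theorem A.7]. Hence $M^{(c)}\in\operatorname{susp}X^{(c)}\subseteq\operatorname{susp}X$.

Iterating the defining triangle gives $M^{(j-1)}\in\operatorname{susp}(M^{(j)},M^{(j-1)}[2m])$ for all $m\ge1$. Since $\operatorname{thick}X=\bigcup_m(\operatorname{susp}X)[-m]$, the last object lies in $\operatorname{susp}X$ for large $m$. Descending induction on $j$ proves the claim.

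In general, suppose $M\in\operatorname{thick}\mathcal X$ and $\sup M_{\mathfrak p}\le f_{\mathcal X}(\mathfrak p)$ for all $\mathfrak p$, but $M\notin\mathcal X$. Take $\mathfrak p$ and $\mathbf r$ from Lemma 7.1(2). Choose $X\in\mathcal X$ with $M\in\operatorname{thick}X$ and $\sup M_{\mathfrak p}\le\sup X_{\mathfrak p}$. The claim, applied to $K(\mathbf r)\otimes M_{\mathfrak p}$ and $K(\mathbf r)\otimes X_{\mathfrak p}$, gives a contradiction. So $\mathcal X$ is recovered from its pair.

Conversely, let $\mathcal X$ be defined by a pair $(\mathcal Y,f)$. For $M\in\mathcal Y$, the function $f$ is bounded below on $\operatorname{Supp}M$. So a shift of $M$ lies in $\mathcal X$, and $\operatorname{thick}\mathcal X=\mathcal Y$. For $\mathfrak p\in\operatorname{Supp}\mathcal Y$, the Koszul complex $K(\mathfrak p)$ lies in $\mathcal Y$ by Theorem 7.2. Thus $K(\mathfrak p)[-i]\in\mathcal X$ for all integers $i\le f(\mathfrak p)$, and $f_{\mathcal X}=f$.

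Finally, $\mathfrak p\in\operatorname{Supp}\mathcal Y$ exactly when the vertex over $\mathfrak p$ lies in $\sigma(\mathcal Y)$. By Theorem 7.2, the pairs therefore form a sublattice of a product of distributive lattices. ∎

## 8. Proofs of Theorems B and C

*Proof of Theorem B.* Theorems 7.2 and 7.3 give (1)⇒(2) and (1)⇒(4). The implications (2)⇒(3) and (4)⇒(5) are clear.

The suspended closure of a shift-invariant class is thick. So $\operatorname{Thick}$ is a sublattice of $\operatorname{Susp}$, and (5)⇒(3).

Under (3), Theorem A shows that $R_{\mathfrak m}$ is a complete intersection for every maximal ideal $\mathfrak m$. This property localizes [A3, §7.4], which gives (1). ∎

*Proof of Theorem C.* Thick subcategories of $\mathsf D_{sg}(R)$ correspond to those of $\mathsf D^b(R)$ containing $R$.

Let $R$ be a complete intersection. The first two lattices are intervals in the distributive lattices of Theorem B. The third is the product of $\operatorname{Thick}\mathsf D_{sg}(R)$ and the distributive lattice of grade-consistent functions, by [DT, Theorems 1.2 and 7.4] and [T1, Proposition 10.3].

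Now suppose $R$ is not a complete intersection. By Addendum 6.1, $R\in\mathcal K$. Proposition 2.2 then gives all assertions about $\mathsf D_{sg}(R)$, and hence those about suspended subcategories.

For a thick $\mathcal X\ni R$, put $\overline{\mathcal X}=\mathcal X\cap\operatorname{mod}R$. This is resolving. A complex lies in $\mathcal X$ exactly when its high syzygies lie in $\overline{\mathcal X}$. Thus $\mathcal X\mapsto\overline{\mathcal X}$ is an embedding of posets.

Take $\mathcal X,\mathcal Y,\mathcal Z$ as in (2.1), and let $\mathcal R$ be the resolving closure of $\overline{\mathcal X}\cup\overline{\mathcal Y}$. By the horseshoe lemma, the complexes whose high syzygies lie in $\mathcal R$ form a thick subcategory. It contains $\mathcal X$ and $\mathcal Y$, hence $\mathcal Z$.

For $M\in\mathcal Z\setminus\mathcal X$, a high syzygy of $M$ therefore lies in $(\overline{\mathcal X}\vee\overline{\mathcal Y})\cap\overline{\mathcal Z}$. It does not lie in $\overline{\mathcal X}=\overline{\mathcal X}\vee(\overline{\mathcal Y}\cap\overline{\mathcal Z})$. So the lattice of resolving subcategories is not modular. ∎
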